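# Flips and trits connect the domino tilings of every three-dimensional box

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that any two domino tilings of a three-dimensional box are joined by flips and trits. This answers a question of Milet and Saldanha. No refinement or extra space is used, and the number of moves is polynomial. It follows that the local dimer dynamics on boxes in $\mathbb Z^3$ is ergodic. We also show that flux is the only obstruction to connectivity in cylinders over arbitrary unions of aligned $2\times2$ blocks. Finally, in every dimension $d\ge4$, flips and trits connect the tilings of a box with even sides once each side is lengthened by 2.

## 1. Introduction

Write $[n]=\{1,\dots,n\}$. A *domino tiling* of a finite set $R\subset\mathbb Z^d$ is a perfect matching of the graph induced on $R$. The points of $R$ are called *cells*. If every second edge of a cycle is a domino, we may *switch* the cycle by exchanging its dominoes with its other edges.

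- A *flip* switches a unit square.
- A *trit* switches the hexagon obtained from a unit 3-cube by deleting two antipodal vertices.

### Previous work

Flips connect the tilings of any simply connected planar region (Thurston [Th]). This fails in dimension three, already for the $3\times3\times2$ box. Milet and Saldanha [MS1, MS2] introduced the trit and an integer flip invariant, the twist. They asked whether flips and trits connect the tilings of every box.

The question is repeated in [FKMS] and stated as Conjecture 1 in [HLT], where all 6-cycles are allowed. Chandgotia, Sheffield and Wolfram [CSW, Problem 9.0.1] ask it too, together with the weaker question of whether any bounded cycle length suffices. The 2025 survey [KS2] calls flip and trit connectivity "the driving open question in this area". The best previous results were the following.

- Connectivity holds for boxes of height 2 [MS1].
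- Two tilings with the same flux become connected after sufficiently many $5\times5\times5$ refinements. No bound on the number of refinements was known [FKMS, KS2].
- Over a rectangle of even area with both sides at least 3, tilings with the same twist become flip connected after extra floors are added. The number of floors depends on the rectangle and is not explicit (Saldanha [S]). See [M] for other bases and [KS1] for $d\ge4$.
- Every tiling of a box with all sides at least 2 admits at least one flip or trit (Hartarsky, Lichev and Toninelli [HLT]).

Some hypothesis on the region is needed, since no bounded set of moves works for all contractible regions [PY].

### Results

**Theorem 1.** *Let $LM$ be even. Any two domino tilings of $[L]\times[M]\times[N]$ are joined by a sequence of at most $5(LM)^2N$ flips and trits. Such a sequence can be found in polynomial time.*

Every tileable box has this form after permuting the axes. For the cube of even side $n$ the bound is $5n^5$. The lower bound in [HLT] is of order $n^4$.

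Theorem 1 has two immediate consequences.

- Consider the Markov chain that picks a random unit square or trit hexagon and, if it can be switched, switches it with probability $1/2$. This chain is irreducible, so it converges to the uniform measure on tilings.
- A trit changes the twist by $\pm1$ [FKMS], so the twists of the tilings of a box form an interval of integers.

A *block* in $\mathbb Z^d$ is a set $\prod_j\{2i_j-1,2i_j\}$. Let $D\subset\mathbb Z^2$ be finite, and orient each domino in $D\times[N]$ from its even cell to its odd cell. Two tilings $T,T'$ have the *same flux* if the planar projection of the cycle $T-T'$ has winding number zero around every point of $\mathbb Z^2\setminus D$.

**Theorem 2.** *Let $D\subset\mathbb Z^2$ be a finite union of blocks, possibly with holes. Two tilings of $D\times[N]$ are joined by flips and trits if and only if they have the same flux.*

For these regions, this removes refinement from the flip and trit theorem of [FKMS].

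**Theorem 3.** *Let $d\ge4$ and let $n_1,\dots,n_d$ be even. Put $B=\prod[n_i]$ and $B^+=\prod[n_i+2]$. Extend tilings of $B$ to $B^+$ by tiling each added block with parallel dominoes. Then the extensions of any two tilings of $B$ are joined by flips and trits in $B^+$.*

The added thickness is independent of both the box and the dimension. Some extra room is necessary in general (Section 6.4).

### The idea

Slice the box into floors and count the vertical dominoes between consecutive floors. Wherever this count is strictly concave, an auxiliary directed graph contains an augmenting path. Flips and trits along that path lower the count. A nonnegative convex sequence that vanishes at both ends is zero, so all vertical dominoes can be removed. This leaves a planar problem.

The auxiliary graph uses the checkerboard of squares familiar from domino shuffling [EKLP]. Second differences of the vertical counts appear, for another purpose, in [HLT]. The proof of Theorem 1 occupies Sections 2–4 and is self-contained.

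## 2. Pieces and local exchanges

Let $D\subset\mathbb Z^2$ be finite, coloured as a checkerboard. Put $\varepsilon(v)=1$ for black $v$ and $\varepsilon(v)=-1$ for white $v$.

A *good decomposition* of $D$ is a partition of its edges into *pieces* with two properties:

1. Each piece is a unit square or a single edge.
2. The number $w(v)$ of pieces containing a vertex $v$ is 2, except that at most one black vertex and at most one white vertex may have $w(v)=1$.

Each piece has equally many black and white vertices. Any two of its vertices of opposite colours are adjacent. There are at most $|D|$ pieces.

**Lemma 4.** *Rectangles of even area have good decompositions. So do unions of blocks, with $w\equiv2$.*

*Proof.* Call $\{i,i+1\}\times\{j,j+1\}$ a *window* if $i+j$ is odd. Every edge of $\mathbb Z^2$ lies in exactly one window, and every vertex lies in exactly two. Take as pieces the intersections of windows with $D$ that contain an edge.

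The vertex set of a window consists of two edges lying in adjacent blocks. So a window meets a union of blocks in nothing, an edge, or a square.

Now let $D=[L]\times[M]$, with $L$ even. The only further possibility is that a window meets $D$ in one vertex. This requires $i\in\{0,L\}$ and $j\in\{0,M\}$. If $M$ is even, there is no such window. If $M$ is odd, there are two. They contain $(1,M)$ and $(L,M)$, which have opposite colours. ∎

Fix a good decomposition and a tiling of $D\times[N]$. The set $D\times\{k\}$ is *floor* $k$. A domino contained in a floor is *horizontal*. Let $P_k$ be the set of $v\in D$ for which $(v,k)(v,k+1)$ is a domino, with $P_0=P_N=\varnothing$.

Fix $k$ with $0<k<N$. For a vertex $v$ of a piece $Q$, define
$$n(v,Q)=\#\{\,l\in\{k,k+1\}:\ (v,l)\text{ is covered by a horizontal domino over an edge of }Q\,\}.$$
We say that $Q$ *owns* $v$ if $n(v,Q)=2$, and that $v$ is *vertical* if $v\in P_k$.

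**Lemma 5 (exchange).** *Let $u\ne v$ be vertices of a piece $Q$.*

1. *If they have opposite colours and both are vertical, one flip makes both owned by $Q$.*
2. *If they have opposite colours and both are owned by $Q$, at most three flips make both vertical.*
3. *If they have the same colour, $u$ is vertical and $v$ is owned by $Q$, then one trit or two flips make $v$ vertical and $u$ owned by $Q$.*

*In each case the net change is confined to floors $k,k+1$. It involves only horizontal dominoes over $Q$ and vertical dominoes at $u$ and $v$.*

*Proof.* (1) Flip the two adjacent vertical dominoes.

(2) Consider either of the two floors. If $uv$ is not a domino there, then $Q$ is a square and $u,v$ are covered by two opposite sides of it. A flip then makes $uv$ a domino. Once $uv$ is a domino in both floors, flip this pair.

(3) Here $Q$ is a square $u,a,v,c$. Suppose first that $v$ is matched to $a$ in one floor and to $c$ in the other. These two dominoes and the vertical domino at $u$ admit a trit. It produces $ua$, $uc$ and the vertical domino at $v$.

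Otherwise $v$ is matched to the same vertex, say $a$, in both floors. Flip to make $v$ and $a$ vertical. Then flip the vertical dominoes at $u$ and $a$. ∎

Define a directed graph $\Gamma_k$ whose nodes are the vertices of $D$ and the pieces. For each $v\in Q$, draw an arc according to this table.

| | $n(v,Q)=0$ | $n(v,Q)=1$ | $n(v,Q)=2$ |
|---|---|---|---|
| $v$ black | $v\to Q$ | no arc | $Q\to v$ |
| $v$ white | $Q\to v$ | no arc | $v\to Q$ |

**Lemma 6 (augmentation).** *Let $v_0\to Q_1\to v_1\to\dots\to Q_m\to v_m$, with $m\ge1$, be one of the following in $\Gamma_k$:*

*(a) a simple path such that $v_0$ is black and vertical, and $v_m$ is either black, or white and vertical;*

*(b) a simple cycle containing vertices of both colours.*

*Then Lemma 5 can be applied once to each triple $(Q_i;v_{i-1},v_i)$, in a suitable order. Each internal vertex passes from being owned by one of its two pieces to being owned by the other. (In case (b), all vertices are internal.)*

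*In case (a), at most $2m$ moves are used. The set $P_k$ loses $v_0$. It also loses $v_m$ if $v_m$ is white, and gains $v_m$ if $v_m$ is black.*

*Proof.* By the table, $Q_i$ owns $v_{i-1}$ if $v_{i-1}$ is white, and owns $v_i$ if $v_i$ is black. Exchanges in other pieces do not alter the horizontal dominoes over $Q_i$. Hence the exchange in $Q_i$ is available as soon as the following holds:

$$v_{i-1}\text{ is vertical if it is black,}\qquad v_i\text{ is vertical if it is white.}$$

Indeed, the colour pattern (black, white) is case 1 of Lemma 5, the pattern (white, black) is case 2, and equal colours give case 3.

At the ends of a path, these requirements hold by assumption. A black internal vertex $v_i$ is made vertical by the exchange in $Q_i$, and is needed by the exchange in $Q_{i+1}$. For a white internal vertex the roles are reversed. So it suffices to treat $Q_i$ before $Q_{i+1}$ when $v_i$ is black, and after $Q_{i+1}$ when $v_i$ is white.

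On a path these constraints are acyclic. On a cycle they are acyclic because both colours occur. A suitable order therefore exists, and its effect is as stated.

In case (a) the path begins with a black vertex. Hence case 2 of Lemma 5 occurs at most as often as case 1, which gives the bound $2m$. ∎

## 3. Removing the vertical dominoes

Put $W_k=\sum_{v\in P_k}w(v)$.

**Proposition 7.** *Suppose that $D$ has a good decomposition and that*
$$2W_k>W_{k-1}+W_{k+1}.\tag{1}$$
*Then at most $2|D|$ flips and trits in floors $k,k+1$ decrease $W_k$ and leave every other $W_l$ unchanged.*

*Consequently, at most $2|D|^2N$ moves turn any tiling of $D\times[N]$ into a tiling with only horizontal dominoes.*

*Proof.* Split $W_l=W_l^\bullet+W_l^\circ$ into the contributions of black and white vertices. By (1), after exchanging the colours if necessary,
$$2W_k^\bullet>W_{k-1}^\circ+W_{k+1}^\circ.\tag{2}$$

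Let $\delta$ denote out-degree minus in-degree in $\Gamma_k$. For a piece $Q$,
$$\delta(Q)=\sum_{v\in Q}\varepsilon(v)\bigl(n(v,Q)-1\bigr)=0,$$
because each domino, and $Q$ itself, has equally many black and white vertices. For a vertex $v$,
$$\delta(v)=\varepsilon(v)\Bigl(w(v)-\sum_{Q\ni v}n(v,Q)\Bigr).$$

Put $t(v)=\mathbf 1_{P_{k-1}}(v)+\mathbf 1_{P_{k+1}}(v)$. The sum $\sum_Q n(v,Q)$ is $0$ if $v$ is vertical, and $2-t(v)$ otherwise.

Call $v$ a *target* if it is white and vertical, or if it is black, not vertical, and has $w(v)=1$. Every other vertex falls under one of three cases.

- If $v$ is black and vertical, then $\delta(v)=w(v)$.
- If $v$ is black and not vertical, then $w(v)=2$ and $\delta(v)=t(v)\ge0$.
- If $v$ is white and not vertical, then $\delta(v)=2-w(v)-t(v)\ge-\tfrac12w(v)t(v)$. This inequality is $(2-w(v))(2-t(v))\ge0$.

Let $X$ be the set of nodes reachable from the black vertical vertices, including those vertices themselves. No arc leaves $X$, so $\sum_{x\in X}\delta(x)\le0$. If $X$ contained no target, the three cases and (2) would give
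$$\sum_{x\in X}\delta(x)\ \ge\ W_k^\bullet-\tfrac12\bigl(W_{k-1}^\circ+W_{k+1}^\circ\bigr)\ >\ 0,$$
a contradiction.

So there is a simple directed path from a black vertical vertex $v_0$ to a target $v_m$. It contains $m\le|D|$ pieces. Apply Lemma 6(a).

If $v_m$ is white, two vertical dominoes disappear. If $v_m$ is black, it is the only black vertex of weight 1, so $w(v_0)=2$. Replacing $v_0$ by $v_m$ in $P_k$ then lowers $W_k$ by 1. This proves the first assertion.

Initially $\sum_kW_k\le|D|N$, since there are $|D|N/2$ dominoes. Hence after at most $|D|N$ rounds, (1) fails for every $k$. The sequence $(W_k)$ is then convex and nonnegative, with $W_0=W_N=0$. So it is identically zero. ∎

## 4. Proof of Theorem 1

We need a classical planar fact [Th, STCR], whose short proof we include. Orient the edges of $\mathbb Z^2$ from white to black.

**Lemma 8.** *Let $D$ be a rectangle of even area or a finite union of blocks. Let $f,f'$ be tilings of $D$ such that $f-f'$ has winding number zero around every point of $\mathbb Z^2\setminus D$. Let $g(F)$ be the winding number of $f-f'$ around the centre of a unit square $F$. Then $f$ and $f'$ are joined by $\sum_F|g(F)|$ flips.*

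*Proof.* The set $\mathbb Z^2\setminus D$ has a perfect matching. Use one such matching to extend both $f$ and $f'$ to $\mathbb Z^2$. Every square with $g\ne0$ has all its corners in $D$. If $f\ne f'$, we may assume by symmetry that $\max g>0$.

Take a square $F$ at which $g$ is maximal. Two opposite sides of $F$ have $F$ on their left. If both belong to $f$, flipping them lowers $g(F)$ by 1 and changes no other value, so we can use induction. Otherwise, cross one of these two sides that is not in $f$. This cannot decrease $g$, so we arrive at another maximal square, and we repeat.

If no flip is ever found, we obtain a simple closed curve that crosses only edges outside $f$, always from their left to their right. The inner endpoints of the crossed edges therefore all have the same colour.

But $f$ matches the enclosed lattice points among themselves, so there are equally many of each colour. Since $\mathbb Z^2$ is 4-regular, equally many edges leave the enclosed set from each colour. This is a contradiction. ∎

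*Proof of Theorem 1.* By Lemma 4 and Proposition 7, each of the two tilings can be made horizontal in at most $2(LM)^2N$ moves.

Now apply Lemma 8 in each floor. Its hypothesis is automatic for a rectangle. The function $g$ vanishes outside the rectangle and changes by at most 1 across each edge, so $\sum|g|\le(LM)^2$. The total number of moves is at most $5(LM)^2N$. Every step is found by a graph search. ∎

## 5. Proof of Theorem 2

A flip or trit projects into an edge or a unit square of $D$, so it preserves flux. For the converse, Proposition 7 lets us assume that both tilings are horizontal. Let their floors be $f_1,\dots,f_N$ and $f'_1,\dots,f'_N$.

Draw each piece at the centre of its window, and join it to its vertices by segments. This gives a plane graph $\Lambda$. The segments at black vertices all have one diagonal slope, and those at white vertices have the other. Hence every cycle of $\Lambda$ contains vertices of both colours.

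Let $o_0$ be the sum of all segments, oriented as white $\to$ piece $\to$ black. For a tiling $f$ of $D$, obtain a chain $\hat f$ by rerouting each domino, from white to black, through its piece. Put
$$o(f)=2\hat f-o_0.$$
Since $w\equiv2$, this is a cycle, and it has coefficient $\pm1$ on every segment. So we may regard it as an orientation of $\Lambda$.

The graph $\Gamma_k$ consists of the segments on which $o(f_k)$ and $o(f_{k+1})$ agree, with their common orientation. By Lemma 6(b), we may reverse both orientations along any directed cycle of $\Gamma_k$, and the resulting tiling is again horizontal. The same holds for an edge-disjoint union of directed cycles.

Let $h_k$ be the winding number of $(-1)^ko(f_k)$, as a function on the faces of $\Lambda$. It vanishes on the unbounded face and changes by $\pm1$ across every segment. Its parity on a face therefore depends only on the face. Flips and trits realise the following two operations.

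- **Permuting the $h_k$.** The graph $\Gamma_k$ is Eulerian, and reversing all of it interchanges $h_k$ and $h_{k+1}$.
- **Levelling.** For odd $s>0$, put $U=\{h_k-h_l>s\}$. Replace $h_k$ by $h_k-2\cdot\mathbf 1_U$ and $h_l$ by $h_l+2\cdot\mathbf 1_U$.

To realise the second operation, first permute so that $l=k+1$. On leaving $U$, the function $h_k$ drops by 1 and $h_{k+1}$ rises by 1. So the boundary of $U$ is an edge-disjoint union of directed cycles of $\Gamma_k$. Reversing these has the required effect. Then undo the permutation.

Among the horizontal tilings reachable from $(f_k)$, choose one minimising $\sum_{k,F}h_k(F)^2$. Subject to this, maximise $\sum_{k,F}k\,h_k(F)$. Levelling with $s=3$ shows that $|h_k-h_l|\le2$ everywhere. Levelling with $s=1$ then shows that
$$h_1\le h_2\le\dots\le h_N\le h_1+2.$$
On each face, these inequalities and the parity determine every $h_k$ from $\sum_kh_k$. Normalise the second tiling in the same way.

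For $p\in\mathbb Z^2\setminus D$, the difference $h_k(p)-h'_k(p)$ is $2(-1)^k$ times the winding number of $f_k-f'_k$ around $p$. Equality of flux says that these differences sum to zero. By the normalisation, each of them is zero. Lemma 8 now joins $f_k$ to $f'_k$ for every $k$. ∎

## 6. Proof of Theorem 3

Extend a tiling of any union of blocks in $B^+$ by tiling the remaining blocks with parallel dominoes. Up to flips, the choice of their directions does not matter. Write $T\sim T'$ if the extensions are joined by flips and trits.

Choose a coordinate direction as vertical, and write $B=G\times[N]$. Floors and the sets $P_k$ are defined as before.

### 6.1 Two tools

Let $\mathcal W$ be the group generated by the edges of $G$, with relations $e^2=1$, and $ee'=e'e$ whenever $e,e'$ are disjoint. Identify a matching with the product of its edges. If a tiling has horizontal dominoes $f_1,f_2,\dots$ in successive floors, its *word* is $f_1f_2\cdots\in\mathcal W$.

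Call a string *reduced* if any two occurrences of the same letter are separated by a letter not commuting with it. By Tits' theorem [Ti], reduced strings representing the same element of $\mathcal W$ differ only by commutations of adjacent letters.

**Lemma 9.** *Two tilings of $G\times[N']$ with the same word are joined by flips.*

*Proof.* A horizontal domino with vertical dominoes directly below both its cells slides down two floors by two flips, as in [S, §5]. Two horizontal dominoes stacked directly on each other are removed by one flip. Both operations preserve the word. Apply them until neither is possible.

The resulting string is reduced, since otherwise the upper of two equal letters could slide or cancel. By Tits' theorem, the two resulting tilings have the same sequence of horizontal dominoes in every column. Each of these dominoes lies one floor above the higher of its predecessors in its two columns, or in floor 1 if it has none. So the two tilings coincide. ∎

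To *insert two floors* at a given level, raise all horizontal dominoes above that level by 2 and fill the remaining cells vertically. This preserves the word. By Lemma 9, the result is flip equivalent to the result of inserting the floors at the top. The same applies to any box and any direction.

A *ring* is the boundary 8-cycle of a patch $\Pi=\{a,u,c\}\times\{k-1,k,k+1\}$, where $a,u,c$ is a path in $G$.

**Lemma 10.** *If two tilings $T_1,T_2$ of $G\times[N+2]$ differ by switching a ring, then $T_1\sim T_2$.*

*Proof.* Let $R_1,R_2$ be their matchings on the ring. Since $d\ge4$, some non-vertical coordinate $\xi$ is constant on $\Pi$. In $T_1$, insert two layers perpendicular to $\xi$ next to $\Pi$, on a side towards which the domino at the centre of $\Pi$ does not point. The enlarged box still lies in $B^+$.

The copies of $\Pi$ in the two new layers are then matched to each other. They form a copy of the $3\times3\times2$ box, possibly bent, whose flips and trits are flips and trits of $\mathbb Z^d$. By Theorem 1, we can retile it with $R_1$ in the layer next to $\Pi$, with $R_2$ in the other layer, and with one central domino.

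Now regard $\xi$ as vertical. In the word, the two copies of $R_1$ cancel and leave $R_2$. Lemma 9 finishes the proof. ∎

### 6.2 Separating the blocks

**Lemma 11.** *Every tiling of $B$ is equivalent under $\sim$ to one with $P_k=\varnothing$ for all even $k$, whose horizontal dominoes are vertical translates of the original ones.*

*Proof.* Let $k$ be even, with $0<k<N$ and $2|P_k|>|P_{k-2}|+|P_{k+2}|$. By convexity, as before, it suffices to lower $|P_k|$ by a change of the stated kind within floors $k-1,\dots,k+2$. Renumber these floors $1,\dots,4$.

**An alternating chain.** Identify $(v,j)$ with $(v,j+2)$ for $j=1,2$. The dominoes contained in the four floors become the edges of a bipartite multigraph. Call an edge *lower* if its domino lies in floors 1–2, *upper* if it lies in floors 3–4, and *middle* otherwise.

All degrees are at most 2, and their total shortfall from 2 is $|P_{k-2}|+|P_{k+2}|$. So the multigraph consists of cycles and fewer than $|P_k|$ paths, counting isolated vertices as paths.

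Lower and upper edges alternate. A middle edge can be continued only by a lower edge at one end, and only by an upper edge at the other. A cycle with exactly one middle edge would therefore have odd length, which is impossible. There are $|P_k|$ middle edges, so some component contains two. Choose consecutive edges $e_0,\dots,e_{r+1}$ such that $e_0\ne e_{r+1}$ are middle and the others are not.

Remove the domino $e_0$, and call the result $S_0$. Inductively, $S_i$ will be a tiling with two holes, one in floors 1–2 and one in floors 3–4, lying over the ends of $e_i$.

For $i<r$, one hole lies over the common end of $e_i$ and $e_{i+1}$. The other cell over that end is covered by the domino $e_{i+1}$. *Pivot* this domino about that cell so that it covers the other hole. This gives $S_{i+1}$.

Up to reflecting the four floors, $S_r$ has holes $(u,1)$ and $(q,3)$, with $q$ adjacent to $u$ and with $e_{r+1}$ in column $u$. Replace $e_{r+1}$ by $(u,1)(u,2)$ and $(u,3)(q,3)$. The resulting tiling $T'$ has two fewer middle dominoes. The horizontal dominoes along the chain have simply moved to the other half of the four floors. It remains to show that the original tiling $T$ satisfies $T\sim T'$.

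**Words for the intermediate states.** Define $\omega(S_i)\in\mathcal W$ by taking the product $\cdots f_1f_2f_3f_4\cdots$ of the horizontal dominoes of $S_i$ and making the following insertion.

- If the holes are $(u,2),(u,3)$, insert nothing.
- If the holes are $(p,j),(q,j+2)$ with $e=pq$, insert $m_pem_p$ after $f_{j+1}$. Here $m_v$ is the horizontal domino covering $(v,j+1)$, or 1 if there is none.
- If the holes are $(u,1),(u,4)$, insert $\alpha\beta\alpha\beta$ between $f_2$ and $f_3$. Here $\alpha,\beta$ are the horizontal dominoes covering $(u,2),(u,3)$, with the same convention.

In the second case $f_{j+1}m_pem_p=m_qem_qf_{j+1}$. So the definition is symmetric under reflecting the floors and reversing words. Also, $\omega(S_0)$ is the word of $T$, and $\omega(S_r)$ is the word of $T'$.

We claim that each pivot either preserves $\omega$, or changes it by a ring switch between tilings of $G\times[N+2]$. By symmetry, assume that the lower hole $(u,j)$ stays fixed, so that the pivot is about $(u,j+2)$.

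Suppose first that the pivot is between a horizontal position $e$ and the vertical position. Let $F$ be the set of the other horizontal dominoes in floor $j+2$. For $j=1$, the two words are
$$\cdots f_2\,(\alpha e\alpha)\,F\cdots\qquad\text{and}\qquad\cdots f_2\,(\alpha e\alpha e)\,eF\cdots,$$
which are equal. For $j=2$, both words are $\cdots f_3\,eF\cdots$.

Suppose next that the pivot is from a horizontal position $e'=uq'$ to a horizontal position $e=uq$. Then $(u,j+1)$ is covered by a horizontal domino $m=us$. The two words are
$$\cdots(f_{j+1}m)\,e\,m\,e'\cdots\qquad\text{and}\qquad\cdots(f_{j+1}m)\,e'\,m\,e\cdots.$$
They are equal if $m\in\{e,e'\}$. Otherwise, start from the state before the pivot, in which $e'\in f_{j+2}$, and form the floors
$$\dots,\ f_j,\ \ f_{j+1}\setminus\{m\},\ \ \{e\},\ \ \{m\},\ \ f_{j+2},\ \dots$$
These define a tiling of $G\times[N+2]$ with the first word. Indeed, outside columns $u,s,q$ we have just inserted two floors. In those three columns, the leftover cells form vertical dominoes in floors $(j,j+1)$, $(j+1,j+2)$ and $(j+3,j+4)$ respectively. Switching the ring of $\{q,u,q'\}\times\{j+2,j+3,j+4\}$ gives the second word.

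This proves the claim. Lemmas 9 and 10 now give $T\sim T'$. ∎

Apply Lemma 11 in each direction in turn. Vertical translations do not undo the work done in other directions. We may therefore assume that every domino lies inside a block.

### 6.3 Inside a block

Take any direction other than the first as vertical. Let $K\times\{1,2\}$ be a block with a vertical domino at $v\in K$. Let $\rho$ be the reflection of the cube $K$ in the first coordinate. We shall remove two vertical dominoes from this block.

If $\rho v$ also carries a vertical domino, one flip suffices. Otherwise, remove the domino at $v$. We maintain holes $(x,1)$ and $(y,2)$ with $x$ adjacent to $\rho y$, starting with $x=y=v$. Thus $\rho y$ and $\rho x$ are common neighbours of $x$ and $y$.

Inspect the cells $(\rho y,1)$ and $(\rho x,2)$ alternately, beginning with the former.

- If the inspected cell is covered by a horizontal domino, pivot that domino about the cell onto the hole in its floor. This preserves the condition on the holes.
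- If it is covered by a vertical domino at $u$, replace that domino by $xu$ in floor 1 and $yu$ in floor 2, and stop.

Let $f,f'$ be the original horizontal matchings of the two floors. The process follows the component of $f\cup\rho f'$ that starts at $\rho v$. This component is a path, because $\rho f'$ misses $\rho v$. It avoids $v$, which could only be entered by an edge of $\rho f'$, and hence after an even number of steps. So the process stops. Every new domino is parallel either to the first axis or to a horizontal domino that was removed.

We now simulate the process in $G\times[N+2]$. Let $u$ be a common neighbour of $x,y$ that carries no vertical domino. Let $\omega_u$ be the word of the current state with $(yu)(xu)$ inserted between the two floors. This is the word of a tiling. If $x\ne y$, put $yu$ and $xu$ in the two inserted floors. If $x=y$, the insertion is trivial and the holes form a vertical domino.

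A pivot about $(u,1)$ from $uc$ to $ux$ changes $(uc)(yu)(xu)$ into $(ux)(yu)(cu)$. This is an equality in $\mathcal W$ if $y\in\{x,c\}$, and a ring switch otherwise. Pivots in floor 2 are symmetric.

Between steps, we must pass from one common neighbour $u$ to the other, $u'$. If $x=y$, they coincide. Otherwise $x,u,y,u'$ is a square, and there are two cases.

- If $u'$ carries no vertical domino, a trit in the inserted floors turns $\omega_u$ into $\omega_{u'}$.
- If it does, the process is at its last step. Flip the vertical dominoes at $x$ and $u'$ that enter the first inserted floor. Then flip $xu'$ and $yu$ in that floor. The insertion becomes $(xu')\,(yu')(xu)\,(xu)=(xu')(yu')$, which gives the word of the final tiling.

By Lemmas 9 and 10, the final tiling is equivalent to the initial one. Repeating this removes the dominoes in directions $2,\dots,d$ in turn, and a direction once removed never reappears. So every tiling of $B$ is equivalent to the tiling with all dominoes parallel to the first axis. This proves Theorem 3. ∎

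### 6.4 Extra room is needed in general

Index the coordinates of $\{0,1\}^8$ by $\mathbb F_8$. Put $s(x)=\sum_i x_i\,i$, and fix $\lambda\in\mathbb F_8\setminus\{0,1\}$. Match each even vertex $x$ in direction $\lambda s(x)$. Its partner has $s$-value $(1+\lambda)s(x)$, which determines the direction. So this is a tiling.

Even vertices at distance 2 have different $s$-values, so there is no flip. In a trit, the $s$-values of the three even vertices would satisfy
$$s_j+s_{j+1}=\lambda(s_{j-1}+s_j)\ne0,$$
with indices modulo 3. This forces $\lambda^3=1$, which is impossible since $\mathbb F_8^\times$ has order 7. So this tiling admits no flip and no trit.

For $d\ge4$, we do not know whether cycles of length bounded in terms of $d$ connect the tilings of a box without extra room. In dimension three, the exact order of the diameter and the mixing time remain open.

## References

[CSW] N. Chandgotia, S. Sheffield, C. Wolfram, *Large deviations for the 3D dimer model*, arXiv:2304.08468.

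[EKLP] N. Elkies, G. Kuperberg, M. Larsen, J. Propp, *Alternating-sign matrices and domino tilings I, II*, J. Algebraic Combin. 1 (1992).

[FKMS] J. Freire, C. Klivans, P. Milet, N. Saldanha, *On the connectivity of spaces of three-dimensional domino tilings*, Trans. Amer. Math. Soc. 375 (2022); arXiv:1702.00798.

[HLT] I. Hartarsky, L. Lichev, F. Toninelli, *Local dimer dynamics in higher dimensions*, Ann. Inst. Henri Poincaré D; arXiv:2304.10930.

[KS1] C. Klivans, N. Saldanha, *Domino tilings and flips in dimensions 4 and higher*, Algebraic Combinatorics 5 (2022), 163–185.

[KS2] C. Klivans, N. Saldanha, *Domino tilings beyond 2D*, arXiv:2507.22625.

[M] R. de Marreiros, *Domino tilings of three-dimensional cylinders: regularity of hamiltonian disks*, arXiv:2406.11777.

[MS1] P. Milet, N. Saldanha, *Flip invariance for domino tilings of three-dimensional regions with two floors*, Discrete Comput. Geom. 53 (2015); arXiv:1404.6509.

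[MS2] P. Milet, N. Saldanha, *Domino tilings of three-dimensional regions: flips, trits and twists*, arXiv:1410.7693.

[PY] I. Pak, J. Yang, *The complexity of generalized domino tilings*, arXiv:1305.2154.

[S] N. Saldanha, *Domino tilings of cylinders: the domino group and connected components under flips*, arXiv:1912.12102.

[STCR] N. Saldanha, C. Tomei, M. Casarin, D. Romualdo, *Spaces of domino tilings*, Discrete Comput. Geom. 14 (1995).

[Th] W. Thurston, *Conway's tiling groups*, Amer. Math. Monthly 97 (1990).

[Ti] J. Tits, *Le problème des mots dans les groupes de Coxeter*, Symposia Mathematica 1 (1969).
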